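\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\rt}{\varnothing}
\DeclareMathOperator{\Poi}{Poi}

\title{Linear infection spread for every recurrent\\ frog model on a $d$-ary tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the frog model on the rooted $d$-ary tree has no weakly recurrent phase. For every $d\geq 2$ and every i.i.d.\ initial configuration, recurrence implies that, with exponentially high probability, the visited set contains a ball growing at linear speed and the root is occupied for a positive fraction of the time. Linear growth was previously known for Poisson configurations of density at least $5d^2$. For Poisson configurations, we show that it holds exactly when the density is strictly above the critical value $\mu_c(d)$, and that $\mu_c(d)\sim d/e$.
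\end{abstract}

\section{Introduction}

In the \emph{frog model}, one particle is awake at the root of a graph and some number of particles sleep at each of the other vertices. The particles are called frogs. Those that are awake perform independent simple random walks in discrete time and wake all the frogs at the vertices they reach. The process can be read as the spread of an infection, the infected region being the set of visited sites.

On $\ZZ^d$, the infected region grows linearly and has a limiting shape \cite{AMP,RS}. On the $d$-ary tree, its behavior depends on the density of frogs. At low density, the root is visited only finitely often and some sites are never infected \cite{HJJ2}. Hoffman, Johnson, and Junge proved that at density $5d^2$ or more, the infected region contains a ball whose radius is linear in time \cite{HJJ3}. Recurrence sets in at a density of order $d$ \cite{JJ}, and they asked whether a slower kind of growth occurs in between.

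We show that it does not. As soon as the root is visited infinitely often, the infection spreads at linear speed in every direction. This is true on every $d$-ary tree and for every distribution of the number of frogs per site.

\subsection*{Notation}

Fix $d\geq 2$, and let $\TT_d$ be the infinite tree with root $\rt$ in which every vertex has $d$ children. We write $|v|$ for the level of a vertex $v$, that is, its distance from the root, and $v'$ for its parent. The subtree consisting of $v$ and its descendants is $\TT_d(v)$. A vertex of $\TT_d(v)$ at distance $k$ from $v$ is at \emph{depth $k$ below $v$}.

The numbers $\eta(v)$ of frogs sleeping at the vertices $v\neq\rt$ are i.i.d.\ and finite. We set $q=\P[\eta(v)\geq 1]$ and assume that $q>0$. Each frog has its own simple random walk path, and the paths are independent of each other and of $\eta$. The frogs at each vertex are numbered, so that we can speak of the first one. We write $T_v$ for the time at which $v$ is first visited. The frogs at $v$ wake at time $T_v$ and complete their first step at time $T_v+1$. All finite times are integers.

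The model is \emph{recurrent} if the root is almost surely visited infinitely often, and \emph{transient} if it is almost surely visited finitely often. For any i.i.d.\ initial conditions, one of the two holds \cite[Theorem~4]{HJJ1}. Let $D_t$ be the largest $k$ such that all of level $k$ has been visited by time $t$. Let $V_t$ be the number of visits to the root at times $1,\ldots,t$, and let $O_t\leq V_t$ be the number of these times at which the root is occupied. The letters $c$ and $C$ denote positive constants that depend only on $d$ and the law of $\eta(v)$ and may change from line to line.

\subsection*{Results}

With one frog per site, the model on $\TT_d$ is recurrent for $d=2$ and transient for $d\geq 5$ \cite{HJJ1}. With $\Poi(\mu)$ frogs per site, there is a critical value $\mu_c(d)\in(0,\infty)$ such that the model is transient for $\mu<\mu_c(d)$ and recurrent for $\mu>\mu_c(d)$ \cite[Theorem~1]{HJJ2}. Johnson and Junge showed that $0.24d\leq\mu_c(d)\leq 2.28d$ for large $d$ \cite{JJ}, and Michelen and Rosenberg established a phase transition on all nonamenable trees of bounded degree \cite{MR}. These results concern the ranges of the walks and not their timing.

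The work closest to ours is \cite{HJJ3}. Its Theorems 1.1 and 1.2 state that for Poisson initial conditions with $\mu\geq 5d^2$, the probability that $D_t\leq ct$ decays exponentially and the probability that $V_t\geq ct$ tends to one. We know of no later improvement of the range of $\mu$. Our main result replaces the hypothesis by a necessary and sufficient one.

\begin{theorem}\label{thm:ball}
Consider the frog model on $\TT_d$ with any i.i.d.\ initial conditions. If it is recurrent, then there exist $c,C>0$ such that for all $t$,
\[
\P[D_t\leq ct]\leq Ce^{-ct}.
\]
If it is transient, then $\sup_t D_t<\infty$ almost surely.
\end{theorem}

Two notions of strong recurrence have been considered, one in terms of the number of visits up to time $t$ \cite{HJJ3} and one in terms of the probability of a visit at a given time \cite{HJJ1}. Recurrence implies both.

\begin{theorem}\label{thm:root}
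Suppose that the frog model on $\TT_d$ with i.i.d.\ initial conditions is recurrent. Then there exist $c,C>0$ such that
\begin{enumerate}[(a)]
\item $\P[V_t\leq ct]\leq \P[O_t\leq ct]\leq Ce^{-ct}$ for all $t$;
\item the root is occupied at time $2n$ with probability at least $c$, for all $n$.
\end{enumerate}
\end{theorem}

Thus the answer to \cite[Question~1.3]{HJJ3} is that there is no weak recurrence phase, not even at a single value of $\mu$. The theorem also answers \cite[Open Question~3]{HJJ1}: the one-per-site model is strongly recurrent on $\TT_2$, and it is not weakly recurrent on $\TT_3$, as simulations had suggested it might be.

For Poisson initial conditions, we can say precisely when these theorems apply.

\begin{theorem}\label{thm:critical}
The frog model on $\TT_d$ with i.i.d.-$\Poi(\mu)$ initial conditions is transient at $\mu=\mu_c(d)$. Hence it contains a linearly growing ball if and only if $\mu>\mu_c(d)$. Moreover,
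\[
\lim_{d\to\infty}\frac{\mu_c(d)}{d}=\frac1e.
\]
\end{theorem}

Like the arguments in \cite{HJJ1,HJJ2,JJ,HJJ3}, our proof is a bootstrap, in which a bound on the flow of frogs out of subtrees is used to bound the flow out of the whole tree. Those arguments start from the trivial bound and work with nonbacktracking frogs, and so they need a surplus of frogs. We keep the true paths and start from information supplied by recurrence itself. First, a conservation argument shows that in a recurrent model, a subtree entered by a single frog that stays there sends out infinitely many frogs. It therefore sends out very many of them by some finite time, with probability close to one. Second, we show that this finite-time statement forces a linear flow. The key is to pass the infection along a path through \emph{pairs} of untouched subtrees hanging off it. A step of this relay is slow only if both subtrees are slow, which squares the failure probability and leaves enough room for an induction on time.

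Finite-size criteria of this kind are a standard tool in percolation. Our conclusions parallel those of Zhang \cite{Zhang} for the contact process on homogeneous trees, where local survival implies complete convergence and fails at its critical value; see also \cite{SalzanoSchonmann}. The upper bound on $\mu_c(d)$ in Theorem~\ref{thm:critical} comes from a sharper analysis of the recursion of \cite{JJ}.

\subsection*{Questions}

Our bounds give the right order of growth, but we do not prove that a speed exists.

\begin{question}
Do $D_t/t$ and $O_t/t$ converge in the recurrent phase?
\end{question}

On the $d$-ary tree of height $n$, the time to visit every vertex is of order $n\log n$ when $\mu$ is a large multiple of $d^2$, and it is $\exp(\Theta(\sqrt n))$ when $\mu$ is a small multiple of $d$ \cite{HJJcover}. The leaves cause difficulties that we do not address.

\begin{question}
Is the cover time of order $n\log n$ exactly when $\mu>\mu_c(d)$?
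\end{question}

We also do not decide whether the one-per-site model on $\TT_3$ is recurrent. If it is, then Proposition~\ref{prop:infinite} and Corollary~\ref{cor:spread} show that a finite computation could in principle prove it.

\section{Modified frog models}\label{sec:modified}

We introduce a version of the frog model that lives on a subtree, and we show that it inherits recurrence from the full model. The elementary estimates used here and later are collected in Appendix~\ref{app:misc}.

\subsection{The branch process}

Let $v\neq\rt$. A \emph{seed at $v$} is a simple random walk from $v$ conditioned never to visit $v'$, an event of probability $1-1/d\geq 1/2$. The \emph{branch process at $v$} is the frog model whose initial frog is a seed at $v$ and whose sleeping frogs are those of $\TT_d(v)$, with every frog stopped when it reaches $v'$. The frogs at $v$ are woken at time $0$. A frog that reaches $v'$ is said to \emph{exit}, and $N_t$ denotes the number of exits by time $t\leq\infty$. The law of $(N_t)$ does not depend on $v$. It is convenient to let the branch process at $\rt$ mean the frog model itself.

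A frog \emph{settles at $v$} when it steps from $v'$ to $v$ and never visits $v'$ again. Given its path up to this step, and given that it settles, the remainder of its path is a seed at $v$. This lets us find one branch process inside another.

\begin{lemma}\label{lem:embed}
Let $v$ be a strict descendant of $u$. Suppose that in the branch process at $u$, a frog from outside $\TT_d(v)$ settles at $v$ by time $t$. Form the branch process at $v$ from the remainder of this frog's path and the frogs sleeping in $\TT_d(v)$. Then every step taken at time $s$ in the branch process at $v$ is taken by the same frog by time $t+s$ in the branch process at $u$.
\end{lemma}

\begin{proof}
This is clear for the seed. If a vertex is first visited at time $s$ in the process at $v$, then by induction on $s$ it is visited by time $t+s$ in the process at $u$. Its frogs follow the same paths in both processes and are stopped no sooner in the process at $u$.
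\end{proof}

\subsection{Exploring the process}\label{sec:explore}

We will sometimes reveal a branch process one vertex at a time. List the visited nonroot vertices as $y_1,y_2,\ldots$ in order of first visit, breaking ties by a fixed rule. The \emph{data} at a vertex consist of the number of frogs there and their entire paths, together with any independent marks that we attach to them. Let $\Hh_i$ be generated by the path of the initial frog, the vertices $y_1,\ldots,y_i$, and the data at these vertices.

The first frog to reach a vertex is either the initial frog or a frog woken at a strictly earlier time. Hence $y_i$ and the time of its first visit are $\Hh_{i-1}$-measurable, and given $\Hh_{i-1}$, the data at $y_i$ have their original distribution.

\subsection{Recurrence passes to branches}

Frogs reflect at the root of $\TT_d$, whereas they are lost when they exit a branch. The next result shows that the reflection cannot be responsible for recurrence. Its proof uses the stack construction of Diaconis and Fulton \cite{DF} and a comparison in the style of the least action principle for sandpiles \cite{FLP}.

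\begin{proposition}\label{prop:infinite}
If the frog model on $\TT_d$ is recurrent, then $N_\infty=\infty$ almost surely.
\end{proposition}

\begin{proof}
Fix $v\neq\rt$. Replace the seed in the branch process at $v$ by an unconditioned walk stopped at $v'$, and call the result the \emph{stopped process}. Let $E$ be the event that its initial frog never exits and only finitely many frogs exit. We must show that $\P[E]=0$. Almost surely on $E$, infinitely many frogs are woken, because the initial frog visits infinitely many vertices and its path is independent of $\eta$.

We may construct the stopped process as follows. Give each $x\in\TT_d(v)$ an infinite stack of independent, uniformly random neighbors of $x$. At each time step, the awake frogs at $x$, taken in a fixed order, move to the next unused entries of this stack.

For each $y\in\TT_d(v)$, define the \emph{reflected process at $y$} from the same randomness. It has one frog awake at $y$ and $\eta(x)$ frogs asleep at each strict descendant $x$ of $y$. It reads the same stacks from the beginning, except that all entries equal to $y'$ are deleted from the stack at $y$. This process is a copy of the frog model on $\TT_d$. Thus, almost surely, for every $y$ the reflected process at $y$ visits $y$ infinitely often. We will contradict this on $E$.

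Let $n(x,z)$ be the total number of steps from $x$ to $z$ in the stopped process. Almost surely on $E$, all these numbers are finite. Indeed, if infinitely many steps are taken from $x$, then infinitely many of them lead to $x'$, and repeating this gives infinitely many exits. Set $n(v',v)=1$ to account for the initial frog, and let
\[
J(x)=n(x',x)-n(x,x')
\]
be the net flow into $\TT_d(x)$. Let $\tilde\eta(x)$ equal $\eta(x)$ if $x$ is visited in the stopped process and $0$ otherwise. Every frog that arrives or wakes at $x$ also leaves, and so
\begin{equation}\label{eq:conservation}
\sum_{z:\,z'=x}J(z)=J(x)+\tilde\eta(x).
\end{equation}
Consequently, the sum of $J$ over the vertices at depth $\ell$ below $v$ equals $J(v)$ plus the number of frogs woken at depths less than $\ell$. This is positive for large $\ell$. Hence there is a vertex $y$ with $J(y)\geq 1$, and for this vertex \eqref{eq:conservation} gives
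\begin{equation}\label{eq:surplus}
\sum_{z:\,z'=y}n(y,z)\geq 1+\sum_{z:\,z'=y}n(z,y).
\end{equation}

We claim that the reflected process at $y$ takes at most $n(x,z)$ steps along each directed edge $(x,z)$ of $\TT_d(y)$. Suppose that this holds up to time $t$. Then every vertex it has visited by time $t$ is visited in the stopped process. The number of steps it takes from $x$ by time $t+1$ is the number of arrivals at $x$ by time $t$, plus the number of frogs that began at $x$ and are awake by time $t$. For $x\neq y$, this is at most
\[
\sum_z n(z,x)+\tilde\eta(x)=\sum_z n(x,z).
\]
For $x=y$, it is at most $\sum_{z:\,z'=y}n(y,z)$, by \eqref{eq:surplus}. In both cases, the reflected process reads only stack entries that the stopped process also reads. The claim follows by induction. So the reflected process at $y$ visits $y$ only finitely often, which is the desired contradiction.
\end{proof}

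\section{Strong recurrence for the branch process}\label{sec:strong}

Proposition~\ref{prop:infinite} says nothing about when the exits occur. In this section we show that they occur at a linear rate. Set
\[
\rho=\frac{1}{2(d+1)^5},\qquad \kappa=(q\rho)^2,\qquad \epsilon=\Bigl(\frac{\kappa}{7000}\Bigr)^4,
\]
and define the nonincreasing function
\[
f(t)=\E\bigl[(1-\rho)^{N_t}\bigr].
\]
If each frog is marked independently with probability $\rho$, then $f(t)$ is the probability that no marked frog exits by time $t$. We do not assume recurrence in this section.

\begin{theorem}\label{thm:criterion}
If $f(t_*)\leq\epsilon$ for some $t_*$, then there exists $\gamma>0$ such that $f(t)\leq e^{-\gamma t}$ for all $t\geq t_*$.
\end{theorem}

The proof has three steps. Lemmas~\ref{lem:relay} and~\ref{lem:spread} bound the time to reach a given vertex in terms of $f^2$. Lemma~\ref{lem:exits} bounds $f$ in terms of this time. Combining them gives an inequality for $f$ alone, which we analyze by induction.

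Throughout, $\sigma_1,\sigma_2,\ldots$ are i.i.d.\ random variables taking values in $\{5,6,\ldots\}\cup\{\infty\}$, with
\begin{equation}\label{eq:sigma}
\P[\sigma_i>t+5]=\min\bigl(1,\,2f(t)^2\bigr),\qquad t\geq 0.
\end{equation}
We write $\Sigma_n=\sigma_1+\cdots+\sigma_n$.

\subsection{Relaying the infection}

Suppose that a simple random walk is outside $\TT_d(a)$ and within distance $5$ of $a$. We say that it \emph{dashes to $a$} if it follows the geodesic to $a$ and settles there on arrival. This has probability at least $(d+1)^{-5}(1-1/d)\geq\rho$.

For each vertex $z$, fix two of its children, $z^{(1)}$ and $z^{(2)}$. A \emph{relay} is a sequence of vertices $z_0,\ldots,z_n$ with $n\geq1$ such that the subtrees $\TT_d(z_i)$ are pairwise disjoint and consecutive terms are at distance at most $4$.

\begin{lemma}\label{lem:relay}
Let $z_0,\ldots,z_n$ be a relay in $\TT_d(u)$, and consider the branch process at $u$, possibly after conditioning. Suppose that two frogs from outside $\TT_d(z_0)\cup\cdots\cup\TT_d(z_n)$ settle at $z_0^{(1)}$ and $z_0^{(2)}$ by a fixed time $t_0$, and that the remainders of their paths are independent seeds. Suppose also that the frogs sleeping in $\TT_d(z_0)\cup\cdots\cup\TT_d(z_n)$ have their original distribution and are independent of these seeds. Then for all $t\geq 0$,
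\[
\P[\text{$z_n$ is unvisited at time $t_0+t$}]\leq\P[\Sigma_n>t].
\]
\end{lemma}

\begin{proof}
We proceed in $n$ stages. Stage $i$ begins with independent seeds at $z_{i-1}^{(1)}$ and $z_{i-1}^{(2)}$. Run the two resulting branch processes, which are independent, on a clock started at $0$. Given these processes, the frogs that exit continue from $z_{i-1}$ as independent simple random walks, by the strong Markov property. Each of them dashes to $z_i^{(1)}$ with probability at least $\rho$, and likewise for $z_i^{(2)}$. Let $\tau_i$ be the first time on this clock by which both $z_i^{(1)}$ and $z_i^{(2)}$ have been reached by such a dash.

A given one of these two vertices is unreached at time $t+5$ only if none of the frogs that have exited either process by time $t$ dashes to it. This has probability at most $f(t)^2$. Hence $\P[\tau_i>t+5]\leq 2f(t)^2$, and $\tau_i$ is stochastically dominated by $\sigma_i$.

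If $\tau_i<\infty$, select the first frog to reach $z_i^{(1)}$ by a dash and the first to reach $z_i^{(2)}$ by a dash, breaking ties by a fixed rule. These frogs are distinct, since they settle in disjoint subtrees. Their selection and the value of $\tau_i$ depend on their paths after arrival only through the fact that they settle. Given $\tau_1,\ldots,\tau_i$, the remainders of their paths are therefore independent seeds. They are also independent of the frogs in $\TT_d(z_i),\ldots,\TT_d(z_n)$, which have not been examined. Use these seeds to begin stage $i+1$. If $\tau_i=\infty$, use two auxiliary independent seeds instead.

This construction makes $\tau_1,\ldots,\tau_n$ independent. All the dashes take place within $\TT_d(u)$. By Lemma~\ref{lem:embed} and induction on $i$, if $\tau_1,\ldots,\tau_i$ are finite, then in the branch process at $u$ the selected frogs settle at $z_i^{(1)}$ and $z_i^{(2)}$ by time $t_0+\tau_1+\cdots+\tau_i$. In particular, $z_n$ is visited by time $t_0+\tau_1+\cdots+\tau_n$.
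\end{proof}

To start a relay, we use the frogs that the initial frog wakes on its way to infinity.

\begin{lemma}\label{lem:spread}
Let $u$ be any vertex, possibly the root, and let $x$ be at depth $k\geq 1$ below $u$. In the branch process at $u$, for all $t\geq 0$,
\[
\P[\text{$x$ is unvisited at time $53k+t$}]\leq 3e^{-\kappa k}+\P[\Sigma_{4k}>t].
\]
\end{lemma}

\begin{proof}
There is almost surely a unique ray $u=w_0,w_1,\ldots$ such that for each $j$, the initial frog eventually stays in $\TT_d(w_j)$. Apply Lemma~\ref{lem:walk}(b) with $h=3k$ and $m=50k$, losing a factor of $2$ for the conditioning in the definition of a seed. With probability at least $1-2e^{-k}$, the initial frog stays at depth greater than $3k$ from time $50k$ on. In that case it has visited $w_0,\ldots,w_{3k}$ by time $50k$. Condition on a path of the initial frog with this property. If $x=w_k$, there is nothing more to prove, so assume that $x\neq w_k$.

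For each $j$, let $a_j$ be a child of $w_j$ other than $w_{j+1}$. Call $j\in\{k,k+2,\ldots,3k-2\}$ \emph{successful} if $w_j$ and $w_{j+1}$ both hold frogs, the first frog at $w_j$ dashes to $a_j^{(1)}$, and the first frog at $w_{j+1}$ dashes to $a_j^{(2)}$. These $k$ events are independent, and each has probability at least $(q\rho)^2=\kappa$. So some index is successful except with probability $e^{-\kappa k}$. Condition on the set of successful indices, and let $j$ be one of them. Then two frogs settle at $a_j^{(1)}$ and $a_j^{(2)}$ by time $50k+3\leq 53k$, and the remainders of their paths are independent seeds. We have not examined the sleeping frogs at any vertex off the ray.

Let $w_i$ be the last common ancestor of $w_k$ and $x$, so that $i<k\leq j$. Let $w_i,x_{i+1},\ldots,x_k=x$ be the path from $w_i$ to $x$. For $i<l<k$, let $b_l$ be a child of $x_l$ other than $x_{l+1}$. Consider the sequence
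\[
a_j,\ a_{j-1},\ \ldots,\ a_{i+1},\ b_{i+1},\ \ldots,\ b_{k-1},\ x.
\]
The subtrees rooted at these vertices are disjoint from each other and from the ray. Consecutive terms are at distance at most $3$, except that $a_{i+1}$ and $b_{i+1}$ are at distance $4$. So the sequence is a relay with at most $4k$ terms, and Lemma~\ref{lem:relay} applies to it with $t_0=53k$. Finally, $2e^{-k}+e^{-\kappa k}\leq 3e^{-\kappa k}$.
\end{proof}

\subsection{From visited vertices to exits}

There are $d^j$ vertices at depth $j$, and a frog from one of them exits with probability $d^{-j-1}$. Every level that is at least half visited therefore contributes a constant to the expected number of exits.

\begin{lemma}\label{lem:exits}
Let $u\neq\rt$, and let $x$ be at depth $k\geq 1$ below $u$. In the branch process at $u$, for all $t\geq 0$,
\[
f(t+6k)\leq e^{-\kappa k}+2\,\P[\text{$x$ is unvisited at time $t$}].
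\]
\end{lemma}

\begin{proof}
Mark each frog independently with probability $\rho$, and explore the process as in Section~\ref{sec:explore}. Let $X_i$ be the indicator that $y_i$ is at depth less than $k$, that it is visited by time $t$, and that it holds a first frog which is marked and exits within $6k$ steps. Then $f(t+6k)\leq\P[\sum_i X_i=0]$. Let $p_i=\P[X_i=1\mid\Hh_{i-1}]$. By Lemma~\ref{lem:walk}(a), if $y_i$ is at depth $j<k$ and is visited by time $t$, then $p_i\geq q\rho d^{-j-1}/2$.

Let $A$ be the event that at least half of the vertices at depth $k$ are visited by time $t$. By symmetry and Markov's inequality,
\[
\P[A^c]\leq 2\,\P[\text{$x$ is unvisited at time $t$}].
\]
The visited set is connected, so on $A$, at least half of the vertices at each smaller depth are visited too. Since $q\rho\leq 1/(8d)$, on $A$ we have
\[
\sum_i p_i\geq\sum_{j=0}^{k-1}\frac{d^j}{2}\cdot\frac{q\rho}{2d^{j+1}}=\frac{q\rho k}{4d}\geq 2\kappa k.
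\]
Lemma~\ref{lem:martingale}(a) now gives $\P[\sum_iX_i=0,\ A]\leq e^{-\kappa k}$.
\end{proof}

\subsection{Closing the bootstrap}

Lemmas~\ref{lem:spread} and~\ref{lem:exits} together show that whenever $k\geq1$ and $t\geq 59k$,
\begin{equation}\label{eq:key}
f(t)\leq 7e^{-\kappa k}+2\,\P[\Sigma_{4k}>t-59k].
\end{equation}
By \eqref{eq:sigma}, the right-hand side involves $f$ only at times earlier than $t$, and only through its square.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Set
\[
\gamma=\frac{\kappa}{27(4t_*+79)}.
\]
We prove that $f(t)\leq e^{-\gamma t}$ for $t\geq t_*$ by induction on $t$. If $t_*\leq t\leq 9/\gamma$, then $f(t)\leq\epsilon\leq e^{-9}\leq e^{-\gamma t}$. Now let $t>9/\gamma$, and assume the bound at times $t_*,\ldots,t-1$. Take $k=\lceil 2\gamma t/\kappa\rceil$. Then $k\leq 3\gamma t/\kappa$, and so
\begin{equation}\label{eq:budget}
59k+4k(t_*+5)=k(4t_*+79)\leq t/9.
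\end{equation}

Define the truncated variables
\[
Y_i=\min\bigl((\sigma_i-t_*-5)^+,\ t-t_*\bigr).
\]
If $\Sigma_{4k}>t-59k$, then $Y_1+\cdots+Y_{4k}\geq 8t/9$. This follows from \eqref{eq:budget} directly if no $Y_i$ equals $t-t_*$, and from $t_*\leq t/9$ otherwise.

For $0\leq s<t-t_*$, we have both $f(t_*+s)\leq\epsilon$ and $f(t_*+s)\leq e^{-\gamma s}$. Hence
\[
\P[Y_i>s]\leq 2f(t_*+s)^2\leq 2\epsilon^{1/4}e^{-7\gamma s/4}.
\]
Summing by parts and using $\gamma\leq 1/2$,
\[
\E e^{3\gamma Y_i/2}=1+\bigl(e^{3\gamma/2}-1\bigr)\sum_{s=0}^{t-t_*-1}e^{3\gamma s/2}\,\P[Y_i>s]
\leq 1+2\epsilon^{1/4}\,\frac{e^{3\gamma/2}-1}{1-e^{-\gamma/4}}\leq 1+48\epsilon^{1/4}.
\]
Our choice of $\epsilon$ gives $4k\cdot 48\epsilon^{1/4}\leq 576\gamma t/7000\leq\gamma t/12$. By Markov's inequality,
\[
\P[\Sigma_{4k}>t-59k]\leq\exp\Bigl(-\frac{3\gamma}{2}\cdot\frac{8t}{9}+\frac{\gamma t}{12}\Bigr)=e^{-5\gamma t/4}.
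\]
Substituting into \eqref{eq:key} and using $\gamma t>9$, we obtain
\[
f(t)\leq 7e^{-2\gamma t}+2e^{-5\gamma t/4}\leq 9e^{-9/4}e^{-\gamma t}\leq e^{-\gamma t}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:spread}
Suppose that $f(t_*)\leq\epsilon$ for some $t_*$. Then there exist $c,C>0$ such that the following holds for every vertex $u$, including the root, and all $t$. With probability at least $1-Ce^{-ct}$, the branch process at $u$ visits all vertices at depth at most $ct$ below $u$ by time $t$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:criterion} and \eqref{eq:sigma}, $M=\E e^{\gamma\sigma_1}$ is finite. We may assume that $t$ is large. Let $k=\lfloor\delta t\rfloor$ for a small constant $\delta>0$. By Lemma~\ref{lem:spread}, a given vertex at depth $k$ is unvisited at time $t$ with probability at most
\[
3e^{-\kappa k}+e^{-\gamma(t-53k)}M^{4k}\leq Ce^{-c_1t}
\]
for some $c_1>0$, provided that $\delta$ is small enough. The same bound then holds for every vertex at smaller depth, since such a vertex is visited before its descendants are. Let $c=\min\bigl(\delta,\,c_1/(1+\log d)\bigr)$, and take a union bound over the at most $d^{ct}$ vertices at depth $\lfloor ct\rfloor$.
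\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
If the model is recurrent, then $f(t)\to 0$ by Proposition~\ref{prop:infinite} and bounded convergence. Corollary~\ref{cor:spread} with $u=\rt$ gives the bound on $D_t$, after an adjustment of the constants.

For the second statement, consider for each $v\neq\rt$ the event that $v$ holds a first frog whose path hits the root. These events are independent, and their probabilities $qd^{-|v|}$ have infinite sum. So infinitely many of them occur, almost surely, and if every vertex is visited then the root is visited infinitely often. In a transient model, some vertex $v$ is therefore never visited, and $D_t<|v|$ for all $t$.
\end{proof}

We turn to Theorem~\ref{thm:root}. Let $r_j(y)$ be the probability that a simple random walk from $y$ is at the root after $j$ steps, with $r_j(y)=0$ for $j<0$. Define
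\[
\Lambda_s=\sum_{y\neq\rt}r_{s-T_y}(y),
\]
where unvisited vertices contribute nothing. This random variable measures the rate at which frogs arrive at the root at time $s$. Let $(S_j)$ be a simple random walk from the root, independent of the frog model. By reversibility and symmetry,
\begin{equation}\label{eq:reverse}
r_j(y)=\frac{d}{d+1}\,d^{-|y|}\,\P\bigl[|S_j|=|y|\bigr],\qquad y\neq\rt.
\end{equation}
We bound $\Lambda_s$ from above always, and from below on average.

\begin{lemma}\label{lem:upper}
For every $s$, we have $\Lambda_s\leq 2$ almost surely.
\end{lemma}

\begin{proof}
Fix a realization of the frog model. By \eqref{eq:reverse}, $\Lambda_s$ is at most the average, over a uniformly random ray $\rt,x_1,x_2,\ldots$, of the expected number of $k\geq 1$ such that $T_{x_k}\leq s$ and $|S_{s-T_{x_k}}|=k$. Fix the ray as well. The times $s-T_{x_k}$ are strictly decreasing in $k$. If the earliest coincidence for the walk $S$ occurs at level $k$, then the later ones occur at distinct levels $k-j$ with $j\geq1$. The walk returns to level $k-j$ with probability $d^{-j}$. So the expected number of coincidences is at most $1+\sum_{j\geq1}d^{-j}\leq 2$.
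\end{proof}

\begin{lemma}\label{lem:lower}
If the frog model is recurrent, then $\inf_{n\geq1}\E\Lambda_{2n}>0$.
\end{lemma}

\begin{proof}
Fix a ray $\rt=x_0,x_1,\ldots$, and write $A_k=T_{x_k}$, which is finite by Theorem~\ref{thm:ball}. Let $H_k$ be the time at which $S$ first reaches level $k$, and let $Z_k=A_k+H_k$. This is a strictly increasing sequence of even integers with $Z_0=0$. Let $s\geq 2$ be even. By \eqref{eq:reverse} and symmetry,
\[
\E\Lambda_s=\frac{d}{d+1}\sum_{k\geq1}\P\bigl[A_k\leq s,\ |S_{s-A_k}|=k\bigr].
\]
The $k$th event occurs if $Z_k=s-2j$ and $S$ alternates between levels $k+1$ and $k$ for the $2j$ steps following time $H_k$. Thus, for any integer $L\geq1$,
\[
\E\Lambda_s\geq\frac23\Bigl(\frac{d}{(d+1)^2}\Bigr)^{L}\,\P\bigl[\text{$Z_k\in[s-2L,s]$ for some $k\geq1$}\bigr].
\]
If $s\leq 2L$, the last probability is at least $\P[Z_1=2]=1/d$. It remains to find $L$ such that it is at least $1/2$ for all $s>2L$. In other words, we must show that $(Z_k)$ is unlikely to jump over a long interval.

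Let $\Ff_t$ be generated by the steps taken by all frogs up to time $t$. Given $\Ff_{A_k}$, the frogs that have already moved continue as independent simple random walks, and the frogs of $\TT_d(x_k)$ have their original distribution. For $k\geq1$, choose by a fixed rule one of the frogs arriving at $x_k$ at time $A_k$, and fix a child $a_k\neq x_{k+1}$ of $x_k$. Let $G_k$ be the event that the chosen frog settles at $a_k$ with its next step. Let $G_0$ be the sure event.

The events $G_1,\ldots,G_{k-1}$ are determined by $\Ff_{A_k}$ and the future paths of frogs that lie in $\TT_d(a_1)\cup\cdots\cup\TT_d(a_{k-1})$ at time $A_k$. The chosen frog at $x_k$ is not among these. Hence for $k\geq1$,
\begin{equation}\label{eq:good}
\P[G_k\mid\Ff_{A_k},G_1,\ldots,G_{k-1}]=\alpha,\qquad\text{where }\alpha=\frac{d-1}{d(d+1)}.
\end{equation}
Let $k^+$ be the least index greater than $k$ for which $G_{k^+}$ occurs. We claim that for all $k\geq0$ and $m\geq1$,
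\begin{equation}\label{eq:gap}
\P\bigl[G_k,\ Z_{k^+}-Z_k>m\bigm|\Ff_{A_k},H_k\bigr]\leq Ce^{-cm}.
\end{equation}
Let $j=\lfloor\delta m\rfloor$ for a small constant $\delta>0$. The event in \eqref{eq:gap} implies one of the following:
\begin{enumerate}[(i)]
\item none of $G_{k+1},\ldots,G_{k+j}$ occurs;
\item $H_{k+j}-H_k>m/2$;
\item $G_k$ occurs and $A_{k+j}-A_k>m/2$.
\end{enumerate}
The first has conditional probability $(1-\alpha)^j$ by \eqref{eq:good}. The second has conditional probability at most $Ce^{-cm}$ by Lemma~\ref{lem:walk}(b). For the third, observe that if $k\geq1$ and $G_k$ occurs, then the chosen frog settles at $x_k$ at time $A_k$. Given $\Ff_{A_k}$ and that this frog settles at $x_k$, the resulting branch process at $x_k$ has its usual law. So Lemma~\ref{lem:embed} and Corollary~\ref{cor:spread} bound the conditional probability of (iii) by $Ce^{-cm}$. For $k=0$, Corollary~\ref{cor:spread} applies directly. This proves \eqref{eq:gap}.

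Now let $s>2L$, and suppose that no $Z_k$ lies in $[s-2L,s]$. Let $k\geq0$ be the largest index such that $G_k$ occurs and $Z_k<s-2L$. Then $Z_{k^+}>s$. By \eqref{eq:gap}, the probability of this scenario is at most
\[
\sum_{m>2L}\sum_{k\geq0}\P\bigl[Z_k=s-m,\ G_k,\ Z_{k^+}-Z_k>m\bigr]
\leq\sum_{m>2L}Ce^{-cm}\sum_{k\geq0}\P[Z_k=s-m].
\]
The inner sum on the right is at most $1$ because $(Z_k)$ is strictly increasing. So the bound is below $1/2$ when $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
In both parts, we explore the frog model as in Section~\ref{sec:explore}, define indicators $X_i$, and write $p_i=\P[X_i=1\mid\Hh_{i-1}]$.

For part~(a), we build up a set of times at which the root is occupied. Let $M_0$ be empty. If $y_i$ holds a first frog, and this frog first reaches the root at a time $s\leq t$ not in $M_{i-1}$, set $X_i=1$ and $M_i=M_{i-1}\cup\{s\}$. Otherwise set $X_i=0$ and $M_i=M_{i-1}$. The union $M$ of these sets satisfies $|M|=\sum_iX_i\leq O_t$.

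Let $h_i$ be the probability that a simple random walk from $y_i$ reaches the root within $t-T_{y_i}$ steps. Then
\[
p_i\geq qh_i-q\sum_{s\in M}r_{s-T_{y_i}}(y_i),
\]
and so $\sum_ip_i\geq q\sum_ih_i-2q|M|$ by Lemma~\ref{lem:upper}. Let $k=\lfloor\delta t\rfloor$, where $\delta\leq1/12$ is small enough that Theorem~\ref{thm:ball} gives $\P[D_{\lfloor t/2\rfloor}<k]\leq Ce^{-ct}$. If $D_{\lfloor t/2\rfloor}\geq k$, then the frogs at levels $1,\ldots,k$ all take at least $6k$ steps by time $t$, and Lemma~\ref{lem:walk}(a) shows that $\sum_ih_i\geq k/2$. If also $O_t\leq qk/32$, then $\sum_iX_i\leq qk/32$ while $\sum_ip_i\geq qk/4$. By Lemma~\ref{lem:martingale}(a),
\[
\P[O_t\leq qk/32]\leq Ce^{-ct}+e^{qk/32-qk/8}.
\]
This proves~(a).

For part~(b), let $n\geq1$, and let $X_i$ be the indicator that $y_i$ holds a first frog and that this frog is at the root at time $2n$. Then $\sum_ip_i=q\Lambda_{2n}\leq2$. By Lemma~\ref{lem:martingale}(b), the root is occupied at time $2n$ with probability at least $q\,\E\Lambda_{2n}/3$. Lemma~\ref{lem:lower} completes the proof.
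\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Suppose that the model is recurrent at some $\mu>0$. By Proposition~\ref{prop:infinite}, $f(t_*)<\epsilon$ for some $t_*$. The variable $N_{t_*}$ depends only on the seed and the data at finitely many vertices, so $f(t_*)$ is continuous in $\mu$. So is $\epsilon$, as $q=1-e^{-\mu}$. Hence $f(t_*)<\epsilon$ still holds at a slightly smaller density. At that density, every vertex is almost surely visited by Corollary~\ref{cor:spread}, and so the model is recurrent by the second statement of Theorem~\ref{thm:ball}. Since $\mu_c(d)>0$ and the model is transient below $\mu_c(d)$, it cannot be recurrent at $\mu_c(d)$.

The second assertion now follows from Theorem~\ref{thm:ball}. The limit follows from Propositions~\ref{prop:transient} and~\ref{prop:recurrent} below.
\end{proof}

\appendix

\section{The critical density for large $d$}\label{app:critical}

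The constant $1/e$ has a simple explanation. Suppose that $\mu\approx bd$ with $d$ large, and that a visited subtree sends about $\lambda$ frogs to its parent. Each child of a visited vertex is then visited with probability about $1-e^{-\lambda}$, which suggests that $\lambda=b+\lambda(1-e^{-\lambda})$. This equation reads $\lambda e^{-\lambda}=b$, and it has a solution only if $b\leq1/e$. The two propositions below give the proof.

\begin{proposition}\label{prop:transient}
Fix $0<b<1/e$. For all large $d$, the frog model on $\TT_d$ with i.i.d.-$\Poi(bd)$ initial conditions is transient.
\end{proposition}

\begin{proof}
Let $\mu=bd$ and $a=1-1/e$. Let $\Cc_0$ be the range of the initial frog, and let $\Cc_{n+1}$ be the union of $\Cc_n$ with the ranges of all frogs that start in $\Cc_n$. These sets are connected, contain the root, and increase to the set of visited vertices. We show by induction on $n$ that for large $d$,
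\begin{equation}\label{eq:decay}
\P[x\in\Cc_n]\leq a^{|x|}\qquad\text{for all $x$.}
\end{equation}
This shows that a vertex other than the root has positive probability of never being visited, and so the model is transient by Theorem~\ref{thm:ball}.

By Lemma~\ref{lem:walk}(c), $\P[x\in\Cc_0]\leq(d-1)^{-|x|}$, which gives the case $n=0$. Assume \eqref{eq:decay} for $n$, and fix $x$ with $|x|=k\geq1$. Let $h(y)$ be the probability that a simple random walk from $y$ hits $x$. Delete all sleeping frogs whose paths hit $x$, and let $\Cc_m^-\subseteq\Cc_m$ be the sets defined as above using the remaining frogs.

If no deleted frog starts in $\Cc_n^-$, then $\Cc_{n+1}=\Cc_{n+1}^-$. If the initial frog misses $x$, then all the sets $\Cc_m^-$ avoid $\TT_d(x)$. So $x\in\Cc_{n+1}$ implies that either $x\in\Cc_0$ or some deleted frog starts in $\Cc_n^-\setminus\TT_d(x)$. By Poisson thinning, the deleted frogs are independent of the others, and their numbers at the vertices $y\neq\rt$ are independent with laws $\Poi(\mu h(y))$. Therefore
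\begin{equation}\label{eq:onestep}
\P[x\in\Cc_{n+1}]\leq(d-1)^{-k}+\E\bigl[1-e^{-(W_1+\cdots+W_k)}\bigr]
\leq(d-1)^{-k}+\E\bigl[1-e^{-W_1}\bigr]+\sum_{j=2}^k\E W_j,
\end{equation}
where $W_j$ is the sum of $\mu h(y)$ over those $y\in\Cc_n$ whose last common ancestor with $x$ is at level $k-j$.

There are at most $d^i$ candidates for $y$ at depth $i$ below this ancestor. For each of them, $h(y)\leq d^{-i}(d-1)^{-j}$ by Lemma~\ref{lem:walk}(a) and~(c). By the inductive hypothesis,
\[
\E W_j\leq\mu(d-1)^{-j}\sum_{i\geq0}a^{k-j+i}=e\mu\,a^k\bigl(a(d-1)\bigr)^{-j}.
\]
Next, $W_1=0$ unless $x'\in\Cc_n$, an event of probability at most $a^{k-1}$. We apply Jensen's inequality conditionally on this event and use that $p(1-e^{-w/p})$ is increasing in $p$ and in $w$. This gives
\[
\E\bigl[1-e^{-W_1}\bigr]\leq a^{k-1}\bigl(1-e^{-e\mu/(d-1)}\bigr).
\]
Substituting into \eqref{eq:onestep}, for large $d$ we get
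\[
a^{-k}\,\P[x\in\Cc_{n+1}]\leq\frac{1}{a(d-1)}+\frac{1-e^{-e\mu/(d-1)}}{a}+e\mu\sum_{j\geq2}\bigl(a(d-1)\bigr)^{-j}.
\]
The right-hand side does not depend on $k$ or $n$, and it tends to $(1-e^{-eb})/a<1$ as $d\to\infty$. This completes the induction.
\end{proof}

For the other direction, we use the following facts from \cite[Section~3.1]{JJ}. Let $\mu=b(d+1)$. There is a law $\nu$ on $\{0,1,\ldots\}\cup\{\infty\}$ that is stochastically dominated by the law of the total number of visits to the root. It is a fixed point of an operator $\Bb$ on such laws that preserves stochastic domination. For $\lambda\geq0$, the law $\Bb\Poi(\lambda)$ is the Poisson mixture with random mean
\[
Y=b+\lambda U/d.
\]
Here $U$ is the final number of infected individuals in the following epidemic on $\{1,\ldots,d\}$. Individual $1$ is infected at the outset, and each of the others is infected at the outset with probability $1-e^{-b}$. Each infected individual infects each other individual with probability $1-e^{-\lambda/d}$. All these events are independent.

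By \cite[Theorem~3.1(b)]{MSH}, a Poisson mixture with random mean $Y$ dominates $\Poi(\lambda+\delta)$ if and only if $\E e^{-Y}\leq e^{-\lambda-\delta}$. So suppose that for some $\delta>0$,
\begin{equation}\label{eq:gain}
\E e^{\lambda-Y}\leq e^{-\delta}\qquad\text{for all $\lambda\geq0$.}
\end{equation}
Then, as in \cite{JJ}, induction shows that $\nu$ dominates $\Poi(n\delta)$ for every $n$, and the frog model is recurrent.

\begin{proposition}\label{prop:recurrent}
Fix $b>1/e$. For all large $d$, the frog model on $\TT_d$ with i.i.d.-$\Poi(b(d+1))$ initial conditions is recurrent.
\end{proposition}

\begin{proof}
Write $b=1/e+3\delta$. We verify \eqref{eq:gain} using Sellke's construction of the epidemic \cite{Sellke}. Let $Q_2,\ldots,Q_d$ be independent exponential variables with mean one. Let the infected individuals act one at a time, and declare $i$ to be infected after $k\geq0$ of them have acted if $Q_i\leq b+k\lambda/d$. By lack of memory, this produces the correct law for $U$. At the end,
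\begin{equation}\label{eq:sellke}
d-U=\#\{i:Q_i>Y\}.
\end{equation}

First suppose that $\lambda\leq d^{1/4}$. By Hoeffding's inequality, except with probability $de^{-2d^{1/3}}$,
\[
\#\{i:Q_i>b+k\lambda/d\}\leq de^{-b-k\lambda/d}+d^{2/3}\qquad\text{for all $1\leq k\leq d$.}
\]
On this event, \eqref{eq:sellke} gives $U/d\geq1-e^{-Y}-d^{-1/3}$, and hence
\[
Y\geq b+\lambda(1-e^{-Y})-d^{-1/12}.
\]
If we also had $\lambda\geq Y-2\delta$, it would follow that $Ye^{-Y}\geq b-2\delta-d^{-1/12}$. This exceeds $1/e$ for large $d$, which is impossible. So $Y>\lambda+2\delta$ on this event, and for large $d$,
\[
\E e^{\lambda-Y}\leq e^{-2\delta}+de^{d^{1/4}-2d^{1/3}}\leq e^{-\delta}.
\]

Now suppose that $\lambda>d^{1/4}$. By \eqref{eq:sellke} and a union bound,
\[
\P[U=d-j]\leq\binom{d-1}{j}e^{-j(b+(d-j)\lambda/d)}.
\]
When $U=d-j$, we have $\lambda-Y=-b+j\lambda/d$. Thus
\[
\E e^{\lambda-Y}\leq e^{-b}\sum_{j=0}^{d-1}\binom{d-1}{j}e^{-jb}e^{-j(d-1-j)\lambda/d}.
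\]
The terms $j=0$ and $j=d-1$ equal $1$ and $e^{-b(d-1)}$. Any other term is at most $(de^{-\lambda/4})^m$, where $m=\min(j,d-1-j)\geq1$. The sum is therefore $1+o(1)$ as $d\to\infty$, uniformly in $\lambda>d^{1/4}$. Since $b>\delta$, \eqref{eq:gain} holds for large $d$ in this case too.
\end{proof}

\section{Miscellaneous estimates}\label{app:misc}

The estimates in this appendix are standard, and we include their short proofs.

\begin{lemma}\label{lem:walk}
Let $(S_n)$ be a simple random walk on $\TT_d$.
\begin{enumerate}[(a)]
\item If $S_0$ is at depth $j\geq1$ below $v$, then the walk hits $v$ with probability $d^{-j}$, and it does so within $6j$ steps with probability at least $d^{-j}/2$.
\item For any starting point and any integers $h,m\geq0$,
\[
\P\bigl[\text{$|S_n|\leq|S_0|+h$ for some $n\geq m$}\bigr]\leq e^{h/2-m/20}.
\]
\item If $S_0=v'$, then the walk hits $v$ with probability at most $1/(d-1)$.
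\end{enumerate}
\end{lemma}

\begin{proof}
(a) Until it hits $v$, the walk's depth below $v$ increases with probability $d/(d+1)$ and decreases otherwise. This gives the hitting probability. Conditioning on hitting $v$ exchanges the two step probabilities, so the conditional expected hitting time is $j(d+1)/(d-1)\leq3j$. Now apply Markov's inequality.

(b) The process $M_n=2^{-(|S_n|-|S_0|)/2}$ satisfies $\E[M_{n+1}\mid S_0,\ldots,S_n]\leq\frac{2\sqrt2}{3}M_n$. By the maximal inequality for nonnegative supermartingales, the probability in question is at most $2^{h/2}(2\sqrt2/3)^m\leq e^{h/2-m/20}$.

(c) On each visit to $v'$, stepping to another child of $v'$ and never returning is $(d-1)^2/d$ times as likely as stepping to $v$. So the hitting probability is at most $d/(d+(d-1)^2)\leq1/(d-1)$.
\end{proof}

\begin{lemma}\label{lem:martingale}
Let $X_1,X_2,\ldots$ be indicators adapted to a filtration $(\Hh_i)_{i\geq0}$, and let $p_i=\P[X_i=1\mid\Hh_{i-1}]$.
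\begin{enumerate}[(a)]
\item For all $a,b\geq0$, we have $\P\bigl[\sum_iX_i\leq a,\ \sum_ip_i\geq b\bigr]\leq e^{a-b/2}$.
\item If $\sum_ip_i\leq2$ almost surely, then $\P\bigl[\sum_iX_i\geq1\bigr]\geq\frac13\E\sum_ip_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\E[e^{-X_i}\mid\Hh_{i-1}]=1-(1-1/e)p_i\leq e^{-p_i/2}$. So $\exp\sum_{i\leq n}(p_i/2-X_i)$ is a supermartingale with initial value one. Apply Fatou's lemma and Markov's inequality.

(b) Let $I$ be the first index with $X_I=1$. On $\{I<\infty\}$,
\[
\E\Bigl[\sum_{i>I}X_i\Bigm|\Hh_I\Bigr]=\E\Bigl[\sum_{i>I}p_i\Bigm|\Hh_I\Bigr]\leq2.
\]
Hence $\E\sum_ip_i=\E\sum_iX_i\leq3\,\P[I<\infty]$.
\end{proof}

\end{document}
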